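\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\dd}{\, \mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sK}{\mathsf K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cin}{\chi_{\rm in}}
\newcommand{\cout}{\chi_{\rm out}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}

\title[Blow-up for the Boltzmann equation]{Finite time blow-up for the Boltzmann equation with a very soft collision kernel and bounded macroscopic quantities}
\author{Claude}
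\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions of the three-dimensional non-cutoff Boltzmann equation that blow up in finite time while their mass, energy, and entropy densities stay bounded. This is done for every $s\in(0,1)$ and $-2<\gamma<-2s$, with a collision kernel comparable to $|v-v_*|^\gamma\theta^{-2-2s}$. Hence, among such kernels, the condition $\gamma+2s\geq0$ in the conditional regularity theorem of Imbert and Silvestre is sharp. The solutions are spatially homogeneous and radial, they start from smooth compactly supported data, and the blow-up is stable under radial perturbations. The kernel is not a pure power law. It is the standard kernel plus a smooth cutoff term that drives a cascade of evaporative cooling.
\end{abstract}

\maketitle

\section{Introduction}

The distribution $f(t,x,v)\geq 0$ of a dilute gas, with $x\in\mathbb T^3$ and $v\in\R^3$, evolves according to the Boltzmann equation
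\be\label{e.boltzmann}
	\partial_t f+v\cdot\nabla_xf=Q(f,f),\qquad
	Q(g,f)=\int_{\R^3}\int_{\mathbb S^2}B(r,\theta)\big(g(v_*')f(v')-g(v_*)f(v)\big)\dd\sigma\dd v_*,
\ee
where
\[
	r=|v-v_*|,\qquad \cos\theta=\sigma\cdot\frac{v-v_*}{r},\qquad
	v'=\frac{v+v_*}2+\frac r2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac r2\sigma.
\]
We are mainly interested in non-cutoff kernels, that is,
\be\label{e.noncutoff}
	B(r,\theta)\approx r^\gamma\theta^{-2-2s},\qquad \gamma>-3,\quad s\in(0,1),
\ee
in the very soft range $\gamma+2s<0$.

A central question is whether every singularity of~\eqref{e.boltzmann} is macroscopically visible. In other words, one asks whether solutions stay smooth as long as
\be\label{e.macro}
	\frac1C\leq\int f\dd v\leq C,\qquad \int f|v|^2\dd v\leq C,\qquad \int f\log f\dd v\leq C
	\qquad\text{for all }(t,x).
\ee
Imbert and Silvestre~\cite{IS} proved that they do when $\gamma+2s\in[0,2]$; see~\cite[Theorem~3.1]{S22} for the statement under~\eqref{e.noncutoff}. The first step of their program is the $L^\infty$ estimate of~\cite{S16}, whose proof fails when $\gamma+2s<0$. In that range, Henderson and Wang~\cite{HW} established local well-posedness with a view to a continuation criterion, and they suggested adding an $L^p_v$ bound to~\eqref{e.macro}. Henderson, Snelson, and Tarfulea~\cite{HST} obtained such a criterion for $p>3/(3+\gamma+2s)$, and Golding, Henderson, and Silvestre~\cite{GHS} obtained one based on a weighted $L^\infty$ norm. These works leave open whether anything beyond~\eqref{e.macro} is needed.

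For spatially homogeneous solutions,~\eqref{e.macro} is automatic. Following the work of Guillen and Silvestre~\cite{GS} on the Landau equation, Imbert, Silvestre, and Villani~\cite{ISV} showed that the Fisher information of such solutions decreases if $r|\partial_rB|/B$ is below an explicit threshold. This gives global regularity for the inverse power laws, but it uses much more than~\eqref{e.noncutoff}. In the other direction, blow-up has been proved for the inhomogeneous Landau and cutoff Boltzmann equations with very hard potentials~\cite{BCGJVY,JSWZZ}, by a hydrodynamic mechanism. Homogeneous blow-up is known for bosons~\cite{EV} and for a modification of the Landau operator~\cite{Chen}.

We show that~\eqref{e.noncutoff} and~\eqref{e.macro} do not prevent blow-up, however small $|\gamma+2s|$ is. All solutions below are independent of $x$. When $B\les r^\gamma\theta^{-2-2s}$ and $-2<\gamma<-2s$, a \emph{weak solution} is a bounded family $0\leq f(t)\in L^1(\R^3)$ such that, for all $\varphi\in C^2_b(\R^3)$ and all $t$,
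\be\label{e.weak}
	\int f(t)\varphi=\int f_{\rm in}\varphi+\frac12\int_0^t\iint ff_*\int_{\mathbb S^2}B\,\Delta\varphi\dd\sigma\dd v_*\dd v\dd t',
	\qquad \Delta\varphi=\varphi'+\varphi_*'-\varphi-\varphi_*.
\ee
The $\sigma$-integral is taken first in the azimuth, and it is $O(\|\varphi\|_{C^2}\langle r\rangle^{\gamma+2s})$ by Taylor's theorem. For data of finite mass, energy, and entropy, the usual truncation argument~\cite{V98} gives a global weak solution, which is radial if the data is.

\begin{theorem}\label{t.main}
Let $s\in(0,1)$, $-2<\gamma<-2s$, and $p>1$. Let $B_0$ be any kernel with $0\leq B_0\leq C_0r^\gamma\theta^{-2-2s}$. Then there are a time $T_0$, a radial function $0\leq f_{\rm in}\in C_c^\infty(\R^3)$, and a kernel $0\leq B_1\in C^\infty((0,\infty)\times[0,\pi])$ with the following properties.
\begin{enumerate}[(i)]
	\item The kernel $B_1$ vanishes for large $r$, for small $\theta$, and for $\theta\geq\pi/2$, and $|(r\partial_r)^jB_1|\leq C_jr^\gamma$ for all $j\geq0$.
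	\item For every radial weak solution $f$ on $[0,T_0]$ with kernel $B=B_0+B_1$ and data $f_{\rm in}$, there is $T\in(0,T_0)$ such that
	\[
		\lim_{t\nearrow T}\|f(t)\|_{L^p(\R^3)}=\infty.
	\]
	The same holds for all nonnegative radial data sufficiently close to $f_{\rm in}$ in $L^1$.
\end{enumerate}
\end{theorem}

Our second theorem concerns classical solutions. As in~\cite{HW}, $L^{p,n}$ and $H^{j,n}$ denote the Lebesgue and Sobolev spaces with weight $\langle v\rangle^n$.

\begin{theorem}\label{t.classical}
In Theorem~\ref{t.main}, take $B_0=r^\gamma\theta^{-2-2s}\tilde b(\cos\theta)$ with $\tilde b\approx1$, so that $B$ satisfies~\eqref{e.noncutoff}. Let $\cX=H^{j,2}(\R^3)\cap L^{\infty,n}(\R^3)$, with $j\geq5$ and $n$ sufficiently large. There is a unique maximal solution $0\leq f\in L^\infty_{\rm loc}([0,T_*);\cX)$ of~\eqref{e.boltzmann} with data $f_{\rm in}$. It satisfies~\eqref{e.macro} on $[0,T_*)$, and $0<T_*<\infty$.
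\end{theorem}

Thus, in the class~\eqref{e.noncutoff}, the threshold $\gamma+2s=0$ is sharp for every $s$, and a continuation criterion for $-2<\gamma<-2s$ needs a hypothesis beyond~\eqref{e.macro}. Since $r|\partial_rB|/B$ is bounded in Theorem~\ref{t.classical}, the threshold in~\cite{ISV} cannot be replaced by mere boundedness. Taking $B_0=r^\gamma$ and $s$ small in Theorem~\ref{t.main}, we also obtain blow-up for a cutoff kernel $B\approx r^\gamma$, for every $\gamma\in(-2,0)$.

There are two limitations. First, the kernel is designed for the purpose, and the constants in~\eqref{e.noncutoff} are very large. By~\cite{ISV}, some modification of the power law is unavoidable in a homogeneous example with $\gamma>-2$. Conditional regularity for the inhomogeneous equation with an exact very soft power law is not decided here. Second, we do not treat $\gamma\leq-2$.

We now describe the mechanism. Most of the mass lies in a cold \emph{core} near $v=0$. A particle of speed $y$ meets the core at relative speed close to $y$. Hence a kernel supported in thin windows of $r$ prescribes how each spherical shell reacts with the core, while collisions between two shells rarely fall in a window. At each \emph{level} $|v|\approx L^{-i}$, we install three types of collisions.
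\begin{itemize}
	\item In an \emph{emission}, a particle of level $i$ sends a core particle to level $i+1$. It has enough energy to do so about $L^2$ times. This exceeds the factor $L^{|\gamma|}$ by which the process must accelerate at each level.
	\item A \emph{trap} quickly discards the new arrivals by colliding them with the core. It strongly prefers the fastest core particles. Collisions inside the core keep producing such particles, so the core cools while losing little mass.
	\item A \emph{kick} is a grazing collision between two particles of the same level. Kicks free particles from the trap at a rate proportional to the mass already freed. The trap therefore holds for a definite time and then fails abruptly.
\end{itemize}
When a trap fails, the solution has returned to its starting configuration, with velocities smaller by a factor $L$ and times shorter by about $L^{|\gamma|}$. The condition $\gamma+2s<0$ makes the diffusion caused by the mass left behind at larger velocities negligible.

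The idea of engineering a cascade with delayed, abrupt transitions comes from Tao's work on an averaged Navier--Stokes equation~\cite{Tao}. Evaporative cooling is a standard tool in atomic physics~\cite{Hess}. Silvestre~\cite{S26} used a specially designed kernel to show that the entropy production need not be monotone.

\subsection{Notation}\label{s.notation}

Fix $\nu\in(\max\{1,|\gamma|\},2)$, $\alpha=|\gamma+2s|/4$, and $\beta=(2+\gamma)/8$. The construction uses two groups of parameters,
\[
	\Gamma,\ L,\ \bar u^{-1},\ u^{-1},\ \eta^{-1},\ \Lambda,\ \kappa
	\qquad\text{and then}\qquad
	w^{-1},\ \vartheta^{-1},\ h^{-1},\ \eps^{-1},\ \ell^{-1},\ \rho^{-1},\ a^{-1},\ \delta^{-1}.
\]
Each is chosen sufficiently large depending on $\gamma$, $s$, $p$, and all those before it. Constants $c$, $C$, and those implicit in $\les$ and $\approx$ do not depend on these parameters. A subscript, as in $C_L$ or $\les_\kappa$, allows dependence on that parameter and those before it. We write $o(1)$ for a quantity that, with the first group fixed, can be made arbitrarily small by the choice of the second group, uniformly over the solutions considered. We set
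\[
	d_i=L^{-i},\quad q=L^{|\gamma|},\quad b=\lfloor L^2/10\rfloor,\quad k=\frac{\kappa\log\kappa}{q\bar u},\quad \bar a=ad_1,\quad R=a^{\frac2{2+\nu}},\quad y_0=a^{\frac14}.
\]
Since $\gamma>-2$, the ratio $q/b$ is small. We may assume that $L^\alpha\geq8$ and $q^{\beta/4}\geq64$. All cutoffs are smooth with values in $[0,1]$. The cutoff $\chi$ is even, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$.

\subsection{Outline}

In Section~\ref{s.kernel}, we define the kernel and state three estimates on the collision operator. In Section~\ref{s.blowup}, we deduce Theorem~\ref{t.main} from them. The estimates are proved in Section~\ref{s.proofs}, and Theorem~\ref{t.classical} in Section~\ref{s.classical}.

\section{The kernel and estimates on the collision operator}\label{s.kernel}

\subsection{The kernel}

Let $\xi=v-v'=v_*'-v_*$. Then
\be\label{e.kinematics}
	|\xi|=r\sin(\theta/2),\qquad \xi\cdot(v-v_*)=|\xi|^2,\qquad |v'-v_*|^2=r^2-|\xi|^2.
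\ee
We define $\mathcal B=\sum_{\bullet\in\{\sE,\sT,\sK\}}W^\bullet(r)\pi^\bullet(r,\theta)$, where each $\pi^\bullet(r,\cdot)$ is a smooth probability density on $\mathbb S^2$, as follows.

\smallskip\noindent{\bf Emission.} Under $\pi^\sE$, the length $|\xi|$ has a fixed smooth law supported in $[L^{-1}-a^2,L^{-1}+a^2]$, and
\[
	W^\sE(r)=q\sum_{n=0}^{b-1}\chi\Big(\frac{r^2-1+nL^{-2}}{w}\Big).
\]
{\bf Trap.} The density $\pi^\sT\les1$ is supported in $\theta\in[\frac\pi2-\frac1{100},\frac\pi2]$, and
\[
	W^\sT(r)=\kappa\,\chi\Big(\frac{r-1}h\Big)\Big[\Lambda-(\Lambda-1)\chi\Big(\frac{r-1}a\Big)\Big].
\]
Thus $W^\sT\geq\kappa$ if $|r-1|\leq h$, with $W^\sT=\kappa$ if $|r-1|\leq a$ and $W^\sT=\kappa\Lambda$ if $2a\leq|r-1|\leq h$.

\smallskip\noindent{\bf Kick.} The density $\pi^\sK\les\vartheta^{-2}$ is supported in $\theta\in[\vartheta,2\vartheta]$, and
\[
	W^\sK(r)=\frac{kL^4}{\eps}\sum_{0\leq n\leq L^{-4}/\ell}\chi\Big(\frac{r-9/5-n\ell}{\eps\ell}\Big).
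\]
This is a comb of very thin teeth, with $\int W^\sK\approx k$. In contrast, $\int(W^\sE+W^\sT)\les_Lw$.

\smallskip
Until the end of Section~\ref{s.proofs}, we consider kernels of the form
\be\label{e.kernel}
	B=\tilde B_0+\sum_{i\geq i_0}q^i\,\mathcal B(r/d_i,\theta),\qquad 0\leq\tilde B_0\leq\delta r^\gamma\theta^{-2-2s},\qquad i_0\leq-1.
\ee
The $i$th term defines the \emph{collisions of level $i$}. All estimates are uniform in $\tilde B_0$ and $i_0$.

\subsection{Radial solutions}

For a radial solution, let $\mu=\mu_t$ be the image of $f(t,v)\dd v$ under $v\mapsto|v|$. We denote incoming speeds by $y\geq y_*$ and outgoing speeds by $y'$, $y_*'$. For independent uniform directions, $r$ has density $r/(2yy_*)$ on $[y-y_*,y+y_*]$. Hence collisions of level $i$ and type $\bullet$ occur at the rate
\be\label{e.rate}
	\lambda_i^\bullet(y,y_*)=\frac{q^i}{2yy_*}\int_{y-y_*}^{y+y_*}W^\bullet(r/d_i)\,r\dd r,
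\ee
and~\eqref{e.weak} becomes
\be\label{e.radial}
	\frac{d}{dt}\int\varphi\dd\mu=\iint_{y>y_*}\sum_{i,\bullet}\lambda_i^\bullet\,\Ex[\Delta\varphi]\dd\mu(y)\dd\mu(y_*)+(\text{contribution of }\tilde B_0).
\ee
Here $\Ex$ is the average over the outcomes of the collision. Our test functions are constant or proportional to $y^2$ near $0$, so~\eqref{e.radial} converges absolutely by Lemma~\ref{l.pair}.(i) below.

A collision of level $i$ is \emph{regular} if $y_*\leq\rho d_i$, and \emph{irregular} otherwise. By~\eqref{e.kinematics}, regular collisions act as follows, up to errors $O(\rho d_i)$ in the speeds.
\be\label{e.regular}
\begin{array}{ll}
	\sE:& y^2=d_i^2(1-nL^{-2}+O(w)),\quad (y')^2=y^2-d_{i+1}^2,\quad y_*'=d_{i+1};\\[2pt]
	\sT:& |y-d_i|\leq2hd_i,\quad y',y_*'\in[0.70d_i,0.72d_i];\\[2pt]
	\sK:& y/d_i\in\operatorname{supp}W^\sK,\quad y',y_*'\in[\vartheta d_i/2,2d_i].
\end{array}
\ee
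In the first line, $y$ and $y'$ lie in $[0.94d_i,1.01d_i]$.

\subsection{Observables}

Let $\zeta$ be a cutoff that equals $1$ on $[0.93,1.02]$ and is supported in $[0.9,1.05]$. Set
\[
	\cin(y)=\chi\Big(\frac{4(y-1)}h\Big),\quad \cout(y)=\chi\Big(\frac{y-1}{3h}\Big),\quad
	\zeta_b(y)=\sum_{n=0}^{b-1}\Big(1-\frac nb\Big)\chi\Big(\frac{4(y^2-1+nL^{-2})}w\Big).
\]
Writing $[\varphi]_i=\int\varphi(y/d_i)\dd\mu$, we define
\[
	N_i=[\chi(\cdot/2)]_i,\quad V_i=[\zeta]_i,\quad X_i=[\cin]_i,\quad Y_i=[\cout-\cin]_i,\quad U_i=[\zeta-\cout]_i,\quad A_i=[\zeta_b-\cout]_i.
\]
The shell of level $i$ has mass $V_i=X_i+Y_i+U_i$. Of this, $X_i$ is inside the trap, $Y_i$ is at its edge, and $U_i$ is free. The quantity $A_i\in[0,U_i]$ counts free particles that can still emit. We also need the mass of the core and the mass at the very center of the trap of level $1$:
\[
	m=\mu([0,\rho d_{12}]),\qquad Z=\int\chi\Big(\frac{4(y-d_1)}{\bar a}\Big)\dd\mu\leq X_1.
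\]

Everything else is controlled by a single weight. Let $P^-$ be a cutoff, depending only on $L$ and supported in $[1/8,L/2]$, such that
\[
	P^-=0\ \text{ on }[0.69,0.73]\cup[0.94,1.01],\qquad P^-=1\ \text{ on }[\tfrac14,\tfrac L4]\setminus\big([0.68,0.74]\cup[0.93,1.02]\big).
\]
Let $\tilde\zeta$ be a cutoff that equals $1$ on $[0.68,0.74]$ and is supported in $[0.65,0.77]$, and set
\[
	P^+=P^-+\kappa^{-1/2}\tilde\zeta+y^2(\zeta-\cin)+3\kappa^{-1/2}\cin,
	\qquad
	\chi_\sK(y)=\sum_{0\leq n\leq L^{-4}/\ell}\chi\Big(\frac{y-9/5-n\ell}{3\eps\ell}\Big).
\]
Let $P_i=P^-$ for $i\leq11$ and $P_i=P^+$ for $i\geq12$. Let $g_i=L^{\nu i}$ for $i\geq0$ and $g_i=8^i$ for $i<0$. Define
\[
	\psi=\psi^{\rm s}+\psi^{\rm t},\qquad \psi^{\rm s}(y)=\sum_{i\in\mathbb Z}g_iP_i(y/d_i),\qquad \psi^{\rm t}(y)=\eps^{-\beta}\sum_{i\in\mathbb Z}g_i\chi_\sK(y/d_i).
\]
On $[d_i/2,4d_i]$, only the $i$th terms contribute. With $G(y)=1+y^{-\nu}$, we have
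\be\label{e.psi}
	\psi(Ly)\leq\tfrac18\psi(y),\qquad \psi^{\rm s}\les_LG,\qquad\psi^{\rm t}\les\eps^{-\beta}G,\qquad \psi\gtrsim\kappa^{-1/2}y^{-\nu}\ \text{ on }(0,d_{11}/4].
\ee

Near the origin, we replace $\psi$ by the kinetic energy, using a smooth minimum. Let $\phi$ be smooth, even, and convex, with $\phi(t)=|t|$ for $|t|\geq1/3$, and put
\[
	\Phi(z_1,z_2)=\frac{z_1+z_2}2\Big(1-\phi\Big(\frac{z_1-z_2}{z_1+z_2}\Big)\Big).
\]
On the positive quadrant, $\Phi$ is concave, nondecreasing, and $1$-homogeneous. Moreover, $\frac12\min\leq\Phi\leq\min$, and $\Phi=\min$ when one argument is at least twice the other. We set
\[
	\Psi_0=\Phi\Big(\frac{y^2}{\eta a^2},\kappa^3\psi\Big),\qquad \Psi_1=\Phi\Big(\frac{8L^2y^2}{\eta a^2},\kappa^3\psi\Big),\qquad \cW_j=\int\Psi_j\dd\mu.
\]
By~\eqref{e.psi}, each $\Psi_j$ equals its first argument on $[0,R]$ and equals $\kappa^3\psi$ on $[a^{1/3},\infty)$. In particular, it defines an element of $C^2_b(\R^3)$. Also,
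\be\label{e.Psi}
	\Psi_0\leq\Psi_1\leq8L^2\Psi_0,\quad \Psi_0(Ly)\leq\tfrac18\Psi_1(y),\quad \Psi_0\geq y^{-\nu}\text{ on }[R,d_{12}],\quad \Psi_0\gtrsim_L\eta^{-1}\text{ on }[\bar a/8,\rho d_{12}].
\ee

\subsection{The main estimates}

In the next three propositions, $f$ is a radial weak solution with kernel~\eqref{e.kernel} on an interval $[0,\tau]$, where $\tau\leq\Gamma$. We assume that, on this interval,
\be\label{e.boot}
	\cW_0\leq2\qquad\text{and}\qquad N_i\leq2^{13-i}\quad\text{for all }i\leq12.
\ee
The first estimate says that $\cW_0$ and $\cW_1$ are almost decreasing. Let $K_i$ be the total rate of regular kicks of level $i$, and let
\[
	\cD=\iint_{y_*\leq\rho d_1}\lambda_1^\sT(y,y_*)\Psi_0(y_*)\dd\mu(y)\dd\mu(y_*).
\]

\begin{proposition}[Almost monotonicity]\label{p.lyap}
For $j\in\{0,1\}$ and $0\leq t_1\leq t_2\leq\tau$,
\[
	\cW_j(t_2)+\int_{t_1}^{t_2}\Big(\cD+\eps^{-\beta}\sum_{i\leq12}g_iK_i\Big)\dd t\leq\cW_j(t_1)+C_L\kappa^{5/2}\sup_{[0,\tau]}V_{11}+\kappa^{-1/2}.
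\]
\end{proposition}

The second reduces the equation to differential inequalities. Let $E_i$ and $D_i$ be the total rates of emissions and of trap collisions of level $i$ with $y_*\leq\rho d_{12}$. They vanish for $i<i_0$. For $i_0\leq i\leq12$, \eqref{e.rate} gives
\be\label{e.ED}
	q^{i+1}mA_i\leq E_i\leq q^{i+1}mV_i,\qquad D_i\leq\kappa\Lambda q^im(X_i+Y_i).
\ee

\begin{proposition}[Reduced system]\label{p.ode}
There are functions $F_i\geq0$ such that the following hold for $i\leq12$, up to additive errors that are $o(1)$ in $L^1(0,\tau)$, uniformly in $i$.
\begin{enumerate}[(i)]
	\item $\dot N_i\leq0$ and $\dot N_{12}\geq-\sum_{j\leq11}(E_j+D_j)$.
	\item $\dot V_i=E_{i-1}-D_i$, $\ \dot U_i=F_i$, and $\dot A_i\geq F_i-E_i/b$.
	\item $\dot X_i\leq E_{i-1}-\kappa q^imX_i\mathbf 1_{i\geq i_0}$ and $\dot Y_i\leq0$.
	\item For $0\leq i\leq11$, $\ F_i\geq q^i(X_i+Y_i)(qm+ckV_i)$ and $\dot V_i-\dot X_i\leq q^iX_i(3q+CkV_i)$.
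	\item $\dot Z\geq q(m-C_L\eta)A_0-\kappa qmZ-F_1-C_L\eta\cD$.
\end{enumerate}
\end{proposition}

The third says that collisions in the core produce faster particles. It is essential that its constant does not depend on $\Lambda$.

\begin{proposition}[Regeneration of the tail]\label{p.spread}
If $\eta\bar a\leq y_1\leq10\bar a$ and $y_2=(1+L^{-3})y_1$, then
\[
	\int_0^\tau Z\,\mu([y_1,y_2])^2\dd t\les_\eta\int_0^\tau Z\,\mu([y_2,y_0])\dd t+o(1).
\]
\end{proposition}

\section{Blow-up of weak solutions: Theorem~\ref{t.main}}\label{s.blowup}

We call a radial function $0\leq f\in L^1(\R^3)$ \emph{admissible} if
\begin{enumerate}[({A}1)]
	\item $N_{12}=1$, and $N_i\leq2^{12-i}$ for $i\leq12$;
	\item $\cW_0\leq1$;
	\item $V_{-1}\geq\bar u/\Gamma$, $\ A_{-1}\geq V_{-1}/8$, and $V_i\leq2^{-1-i}\Gamma\bar u$ for $i\leq-1$;
	\item $u/2\leq U_0\leq2u$, and $V_i\leq\kappa^{-i/4}$ for $1\leq i\leq11$;
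	\item $X_i+Y_i\leq2^{2-i}\kappa^{-1/2}$ for $i\leq1$.
\end{enumerate}
This describes the moment at which the trap of level $0$ has just failed. By (A4), the bound in (A5) also holds for $i=2$. The next proposition says that admissible states reproduce themselves at the next scale.

\begin{proposition}\label{p.step}
Let $f$ be a radial weak solution on $[0,\Gamma]$ with kernel~\eqref{e.kernel} and admissible data. There are $\tau\in(0,\Gamma)$ and $\bar m\in[0.9,1.1]$ such that $\bar m^{-1}L^{-3}f(\tau,\cdot/L)$ is admissible and $N_{12}\geq0.9$ on $[0,\tau]$.
\end{proposition}

We first show how to conclude.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $B_1=C_0\delta^{-1}\sum_{i\geq-1}q^i\mathcal B(r/d_i,\theta)$. The terms have disjoint supports and $q^i=d_i^\gamma$, so (i) holds. After a linear change of time, $B_0+B_1$ has the form~\eqref{e.kernel}.

Let $f_{\rm in}$ be the sum of three nonnegative smooth radial functions. The first has mass $1$ and is supported in $y\leq a^2$. The other two have masses $\bar u$ and $u$, and they are supported in $|(y/d_i)^2-1+L^{-2}|\leq w/4$ for $i=-1$ and $i=0$, respectively. This function is admissible. Since the test functions are uniformly bounded, so is every nearby nonnegative radial function, once it is divided by its value of $N_{12}$. This division only rescales time by a factor close to $1$.

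Let $f$ be a radial weak solution on $[0,2\Gamma]$ with admissible data. With $\tau$ and $\bar m$ as in Proposition~\ref{p.step}, the function
\[
	\bar m^{-1}L^{-3}f\big(\tau+t/(\bar mq),v/L\big)
\]
is a weak solution with kernel $q^{-1}B(r/L,\theta)$. This kernel has the form~\eqref{e.kernel}, with $i_0-1$ in place of $i_0$. We can therefore iterate, and we obtain times $0=t_0<t_1<\cdots$ with
\[
	t_{j+1}-t_j\leq\Gamma(0.9q)^{-j}\qquad\text{and}\qquad \int_{|v|\leq L^{-j}}f(t,v)\dd v\geq0.9^{j+1}\quad\text{for }t\in[t_j,t_{j+1}].
\]
The first bound shows that each rescaled solution is defined on $[0,\Gamma]$ and that $t_j\nearrow T<2\Gamma$. By H\"older's inequality, the second gives $\|f(t)\|_{L^p}\gtrsim(0.9L^{3-3/p})^j$ on $[t_j,t_{j+1}]$. This tends to infinity because $L$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.step}]
Let $\tau\leq\Gamma$ be the largest time up to which~\eqref{e.boot} holds, $N_{12}\geq0.9$, and $U_1\leq u$. The total mass is finite, so only finitely many of these conditions matter. They hold strictly at $t=0$, so $\tau>0$. Suprema and time integrals below are over $[0,\tau]$ unless indicated. We write $x=V_{-1}(0)\in[\bar u/\Gamma,\Gamma\bar u]$.

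By Proposition~\ref{p.ode}.(i), $N_i\leq N_i(0)+o(1)$. By~\eqref{e.psi} and~\eqref{e.boot}, $0\leq N_{12}-m\les\kappa^{-5/2}$. Hence $0.8\leq m\leq1.1$. Proposition~\ref{p.ode}.(iii) and~\eqref{e.ED} give
\be\label{e.X}
	X_i(t)\leq e^{-0.8\kappa q^it}X_i(0)+\kappa^{-1}\sup V_{i-1}+o(1),
\ee
where the exponential is omitted if $i<i_0$. As $V_{i-1}\leq N_{i-1}\leq2^{14-i}$, we find
\be\label{e.XY}
	X_i+Y_i\leq\tfrac32\cdot2^{2-i}\kappa^{-1/2}\qquad\text{for }i\leq2.
\ee

\smallskip
{\bf Step one: the levels $i\geq2$ stay almost empty.} For $1\leq i\leq11$, let $I_i=q^i\int X_i$. Proposition~\ref{p.ode}.(iii)--(iv) and Gr\"onwall's inequality yield
\be\label{e.gronwall}
	I_i\les\kappa^{-1}\Big(X_i(0)+\int E_{i-1}\Big)+o(1),\qquad
	\sup V_i\les e^{CkI_i}\big(V_i(0)+\sup X_i+qI_i\big)+o(1).
\ee
Since $V_1\leq2u$, we have $\int E_1\les q^2\Gamma u$. As $u\ll\bar u$, this gives $CkI_2\leq\frac1{20}\log\kappa$, and so $V_2\les\kappa^{1/20-1/2}$. We claim that
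\be\label{e.down}
	V_i\leq\kappa^{1/10-i/4}\qquad\text{for }2\leq i\leq11.
\ee
The case $i=2$ has just been shown. If $i\geq3$ and the claim holds for $i-1$, then $I_i\leq\kappa^{-1/2-i/4}$, so $kI_i\leq1$. Also, $X_i\les\kappa^{-i/4}$ by~\eqref{e.X}. Hence $V_i\les\kappa^{-i/4}$, which proves the claim.

In particular, $\kappa^{5/2}V_{11}\leq\kappa^{-3/20}$, and Proposition~\ref{p.lyap} gives
\be\label{e.W}
	\cW_0\leq\tfrac32,\qquad \int\cD\leq\tfrac32,\qquad \cW_1(\tau)\leq\cW_1(t)+1\quad\text{for all }t\leq\tau.
\ee

\smallskip
{\bf Step two: the levels $i\leq-1$ give a steady supply.} Let $S=\sup_{i\leq-1}2^{1+i}\sup V_i$, which is finite by~\eqref{e.boot}. By Proposition~\ref{p.ode}.(ii) and~\eqref{e.ED},
\[
	V_i\leq V_i(0)+1.1\,\Gamma q^i2^{-i}S+o(1)\qquad\text{for }i\leq-1.
\]
Since $q$ and $b$ are large in terms of $\Gamma$, we deduce in turn that
\be\label{e.up}
	S\leq\tfrac32\Gamma\bar u,\qquad V_{-1}\leq2x,\qquad A_{-1}\geq\frac x{10},\qquad \frac x{13}\leq E_{-1}\leq3x.
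\ee
Consequently,
\be\label{e.V0}
	V_0(t)\leq3u+3xt\qquad\text{and}\qquad\int_0^tE_0\leq q(4ut+2xt^2).
\ee

We now bound the loss of core mass. The estimates so far give $\sum_{i\leq11}\int E_i\les_L\bar u$. If $2^{-i}\leq\kappa^{1/4}$, we use
\[
	\int D_i\leq X_i(0)+Y_i(0)+\int E_{i-1}+o(1),
\]
which follows from the equations for $V_i$ and $U_i$. For the other $i$, \eqref{e.ED} and~\eqref{e.XY} give $\int D_i\les\Gamma\Lambda\kappa^{1/2}(q/2)^i$. As $q\geq2^9$, we obtain $\sum_{i\leq11}\int D_i\les_L\bar u+\kappa^{-1/4}$. Thus $N_{12}\geq0.95$. Every condition defining $\tau$ has now been improved, except $\tau\leq\Gamma$ and $U_1\leq u$.

\smallskip
{\bf Step three: the trap of level $0$ lets the supply through.} We have $V_0\geq U_0\geq u/3$. By~\eqref{e.ED} and Proposition~\ref{p.ode}.(iv), $D_0\leq C\kappa\Lambda(ku)^{-1}F_0\leq F_0$, because $k/\kappa\to\infty$ as $\kappa\to\infty$. Since $\dot X_0+\dot Y_0=E_{-1}-D_0-F_0$, it follows that
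\[
	\int_0^tF_0\geq\frac{xt}{26}-4\kappa^{-1/2}.
\]
As $q/b$ is small,~\eqref{e.V0} gives $b^{-1}\int_0^tE_0\leq xt/1000$. The equations for $A_0$ and $U_0$ then yield
\be\label{e.A0}
	A_0(t)\geq\frac{xt}{30}-5\kappa^{-1/2}\qquad\text{and}\qquad A_0(t)\geq V_0(t)-3u-\frac{xt}{1000}.
\ee

\smallskip
{\bf Step four: the trap of level $1$ fails when $x\tau^2\approx\bar u$.} We integrate Proposition~\ref{p.ode}.(v), using~\eqref{e.XY}, \eqref{e.W}, \eqref{e.A0}, and $\int F_1\leq u+o(1)$. This gives
\be\label{e.Z}
	\kappa\int Z\geq\frac{x\tau^2}{140}-2u.
\ee
By Proposition~\ref{p.ode}.(iv), $\dot U_1\geq ckqZ(U_1+k^{-1})$ up to an error $o(1)$. Therefore
\[
	u+\frac1k\geq\frac1{2k}\exp\Big(\frac{c\log\kappa}{\bar u}\Big(\frac{x\tau^2}{140}-2u\Big)\Big).
\]
Since $\log k\leq2\log\kappa$, this forces $x\tau^2\les\bar u$. Thus $\tau\les\Gamma^{1/2}$, and so $\tau<\Gamma$. We conclude that $U_1(\tau)=u$.

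Now~\eqref{e.gronwall} with $i=1$, together with~\eqref{e.V0}, gives
\[
	u\les\kappa^{-1/4+C(\Gamma u+x\tau^2)/\bar u}.
\]
As $\kappa$ is large and $\Gamma u\ll\bar u$, this forces $x\tau^2\gtrsim\bar u$. Hence $x\tau\approx(x\bar u)^{1/2}\gg u$. From~\eqref{e.V0}, \eqref{e.A0}, and~\eqref{e.Z}, we obtain
\be\label{e.newx}
	\Gamma^{-1/2}\bar u\les V_0(\tau)\les\Gamma^{1/2}\bar u,\qquad A_0(\tau)\geq\tfrac12V_0(\tau),\qquad \kappa\int Z\gtrsim\bar u.
\ee

\smallskip
{\bf Step five: the core cools.} For a function $H$ of time, write $\langle H\rangle_Z=\int ZH/\int Z$. Suppose that $|y-d_1|\leq\bar a/2$ and $10\bar a\leq y_*\leq y_0$. Then $2\bar a\leq|r-d_1|\leq hd_1$ with probability at least $1/2$, so $\lambda_1^\sT\geq\kappa\Lambda q/2$. By~\eqref{e.W} and~\eqref{e.newx},
\be\label{e.knife}
	\Big\langle\int_{[10\bar a,y_0]}\Psi_0\dd\mu\Big\rangle_Z\les\frac1{\Lambda\bar u}.
\ee
Let $J(y)=\langle\mu([y,y_0])\rangle_Z$. By~\eqref{e.Psi} and~\eqref{e.knife}, $J(10\bar a)\les_\eta\Lambda^{-1}$. Proposition~\ref{p.spread} and Jensen's inequality give
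\[
	J(y_1)\leq J(y_2)+C_\eta J(y_2)^{1/2}+o(1)\qquad\text{for }\eta\bar a\leq y_1\leq10\bar a,\quad y_2=(1+L^{-3})y_1.
\]
The number of steps needed to pass from $10\bar a$ to $\eta\bar a$ depends only on $L$ and $\eta$. Since $\Lambda$ is chosen after these, $J(\eta\bar a)\leq\eta^2$. Splitting at $\eta\bar a$ and $10\bar a$, we find
\[
	\Big\langle\int_{[0,y_0]}\Psi_0\dd\mu\Big\rangle_Z\leq\frac{2\eta^2\bar a^2+100\bar a^2\eta^2}{\eta a^2}+\frac C{\Lambda\bar u}\leq\frac1{8L^2}.
\]
Hence there is a time $t\leq\tau$ at which $\int_{[0,y_0]}\Psi_1\dd\mu\leq1$. As $\Psi_1=\Psi_0$ on $[y_0,\infty)$, we have $\cW_1(t)\leq3$. By~\eqref{e.W}, $\cW_1(\tau)\leq4$.

\smallskip
{\bf Step six: rescaling.} Let $\bar m=N_{13}(\tau)$. It lies between $m$ and $N_{12}$, hence in $[0.9,1.1]$. The observables of level $i$ of the rescaled function are those of level $i+1$ of $f(\tau)$, divided by $\bar m$.

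Condition (A1) follows from $N_i\leq N_i(0)+o(1)$. By~\eqref{e.Psi}, the new value of $\cW_0$ is at most $\cW_1(\tau)/(8\bar m)\leq1$, which is (A2). Condition (A3) follows from~\eqref{e.up} and~\eqref{e.newx}, as $\Gamma$ is large, and (A5) follows from~\eqref{e.XY}. Finally, (A4) follows from $U_1(\tau)=u$ and~\eqref{e.down}, once we show that $V_{12}(\tau)\les\kappa^{-3}$. For this, $P^+\gtrsim\zeta-\cin$ and~\eqref{e.W} give $V_{12}-X_{12}\les\kappa^{-3}$. Moreover, $X_{12}(\tau)\leq\kappa^{-3}$ by~\eqref{e.X}, \eqref{e.down}, and $\tau\gtrsim\Gamma^{-1/2}$.
\end{proof}

\section{Proof of the estimates on the collision operator}\label{s.proofs}

\subsection{Estimates for a single pair of speeds}

For $y\geq y_*>0$, let
\[
	\omega_i=y^\gamma(d_i/y)^{2+\gamma}\mathbf 1_{d_i\leq3y},\qquad\text{so that}\qquad \sum_i\omega_i(y/d_i)^{4\beta}\les y^\gamma.
\]
We write $\hat y$ for either outgoing speed.

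\begin{lemma}\label{l.pair}
For all $y\geq y_*>0$, the following hold.
\begin{enumerate}[(i)]
	\item The rates satisfy
	\[
		\lambda_i^\sE+\lambda_i^\sT\leq\omega_i\min\Big\{C_\kappa,C_L\frac{wy}{y_*}\Big\},\qquad
		\lambda_i^\sK\les k\omega_i\frac y{y_*},\qquad
		\lambda_i^\sK\les_Lk\omega_i\big(1+\eps^{-1}\mathbf 1_{y_*<\ell d_i}\big).
	\]
	\item For a kick of level $i$ and a Borel set $S\subset d_j\big([0.99,1.01]\cup[1.7,1.9]\big)$,
	\[
		\Ex\,G(\hat y)\les G(y_*+\vartheta d_i)\qquad\text{and}\qquad \mathbb P(\hat y\in S)\les\frac{d_j|S|}{\vartheta^2d_iy}.
	\]
	The same holds for a trap collision, with $1$ in place of $\vartheta$.
	\item We have
	\begin{align*}
		\sum_i\sum_{\bullet\in\{\sE,\sT\}}\lambda_i^\bullet\,\Ex\,\psi(\hat y)&\les_\kappa y^\gamma G(y)\Big(\min\Big\{1,\frac{wy}{y_*}\Big\}^{1-\nu/2}+\eps^\beta\Big),\\
		\sum_i\lambda_i^\sK\,\Ex\,\psi^{\rm t}(\hat y)&\les_\vartheta\eps^\beta y^\gamma G(y)\big(1+\eps^{-1}\mathbf 1_{y_*<3\ell y}\big).
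	\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
A collision of level $i$ has $0.9d_i\leq r\leq2d_i$. Hence $d_i\leq3y$ and $y\leq y_*+2d_i$. Also, $\hat y\leq\sqrt2y$.

(i) By~\eqref{e.rate}, $\lambda_i^\bullet\les\omega_i(y/y_*)\int W^\bullet$. This gives all of the bounds when $y_*\geq y/2$, and it always gives those containing $y/y_*$. If $y_*<y/2$, then $y\approx d_i$, and $\lambda_i^\bullet/\omega_i$ is controlled by the average of $W^\bullet$ over an interval of length $2y_*/d_i$. This average is at most $\sup W^\bullet$. For $W^\sK$, it is also $\les_Lk$ if $y_*\geq\ell d_i$.

(ii) We condition on $(v,v_*)$ and set $\bar v=(v+v_*)/2$. Each outgoing velocity lies on the sphere with center $\bar v$ and radius $r/2$, and its law is at most $C\vartheta^{-2}$ times the uniform one. Thus $\mathbb P(\hat y\leq z)\les(z/\vartheta d_i)^2$, which gives $\Ex\,G(\hat y)\les G(\vartheta d_i)$ because $\nu<2$. If $y_*\geq4\vartheta d_i$, then also $\hat y\geq y_*/2$. This proves the first bound.

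If $|\bar v|\leq r/100$, then $\hat y\in[0.49r,0.51r]$, so $\hat y\notin S$. Otherwise $|\bar v|\gtrsim y$. Under the uniform law, $\hat y^2=|\bar v|^2+r^2/4\pm r\bar v\cdot\sigma$ is uniformly distributed on an interval of length $2r|\bar v|$. The second bound follows.

(iii) The teeth of level $j$, by which we mean the support of $\chi_\sK(\cdot/d_j)$, have measure $\les\eps d_j$. Consider a kick. If $d_i\geq y/100$, we sum (ii) over $d_j\les y$ and get $\Ex\,\psi^{\rm t}(\hat y)\les\eps^{1-\beta}\vartheta^{-2}G(y)$. If $d_i<y/100$, then $\hat y\approx y$, and $\hat y$ lies in a tooth with probability $\les\min\{1,\eps y/(\vartheta^2d_i)\}$. In both cases,
\[
	\Ex\,\psi^{\rm t}(\hat y)\les\eps^\beta\vartheta^{-2}(y/d_i)^{2\beta}G(y).
\]
For a trap collision, the same bound holds with $\vartheta=1$, and $\Ex\,\psi^{\rm s}(\hat y)\les_LG(y)$ by (ii). Together with (i), this handles these two types.

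Now consider an emission. If $y_*\leq d_i/L^2$, then~\eqref{e.kinematics} shows that $\hat y\gtrsim_Ly$ and $\psi^{\rm t}(\hat y)=0$, so (i) suffices. Otherwise $y\les_Ly_*$, and $\lambda_i^\sE\les_Lw\omega_i$. We claim that, in this case, for every Borel set $S$,
\be\label{e.density}
	\lambda_i^\sE\,\mathbb P(\hat y^2\in S)\les_L\omega_i|S|/d_i^2.
\ee
Indeed, we may condition on $|\xi|$, whose law does not depend on $r$. Given $(v,v_*)$, the direction $e=\xi/|\xi|$ has law $\frac r{2\pi}\delta_0(e\cdot(v-v_*)-|\xi|)\dd e$ on $\mathbb S^2$, where $\delta_0$ is the Dirac mass. We bound $rW^\sE(r/d_i)$ by $2qd_i$ and then average over the directions of $v$ and $v_*$ with $e$ fixed. The variables $z=e\cdot v$ and $z_*=e\cdot v_*$ are independent and uniform on $[-y,y]$ and $[-y_*,y_*]$, and
\[
	(y')^2=y^2+|\xi|^2-2|\xi|z,\qquad (y_*')^2=y_*^2+|\xi|^2+2|\xi|z_*.
\]
Integrating one variable against $\delta_0(z-z_*-|\xi|)$, we bound the left side of~\eqref{e.density} by $Cq^{i+1}d_i|S|/(|\xi|yy_*)$. This proves the claim.

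If $d_i<y/100$, then $\hat y\approx y$, and the teeth are hit at a rate $\les_L\omega_i\min\{1,\eps y^2/d_i^2\}\leq\omega_i\eps^{2\beta}(y/d_i)^{4\beta}$. If $d_i\geq y/100$, then the event $\hat y\leq z$ has rate $\les_L\omega_i\min\{w,z^2/y^2\}$, and the teeth of level $j$ are hit at a rate $\les_L\omega_i\eps d_j^2/y^2$. In both cases,
\[
	\lambda_i^\sE\,\Ex\,\psi(\hat y)\les_L\omega_iG(y)\big(w^{1-\nu/2}+\eps^\beta(y/d_i)^{4\beta}\big).
\]
Summing over $i$ finishes the proof.
\end{proof}

\subsection{Consequences of the a priori bounds}

From now on, we assume~\eqref{e.boot}. Let $\dd\hat\mu=G(y)\langle y\rangle^{-\alpha}\mathbf 1_{y\geq R}\dd\mu$. By~\eqref{e.Psi} and $L^\alpha\geq8$,
\be\label{e.mass}
	\int_{[0,R]}y^2\dd\mu\leq2\eta a^2,\quad \int\dd\hat\mu\les_L1,\quad \mu([R,z])\les_L\min\{z^\nu,z^\alpha\},\quad \int_{y\geq a^{1/3}}\psi\dd\mu\leq2\kappa^{-3}.
\ee
The average of $\langle r\rangle^{\gamma+2s}$ over directions is $\les\langle y\rangle^{\gamma+2s}\leq\langle y\rangle^{-\alpha}\langle y_*\rangle^{-\alpha}$. Hence the contribution of $\tilde B_0$ to~\eqref{e.radial} is at most $C_L\delta\|\varphi\|_{C^2}$ in absolute value. This is the only use of the condition $\gamma+2s<0$. All of our test functions have $\|\varphi\|_{C^2}\les_a1$, so this contribution is $o(1)$, and we omit it below.

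We also record that irregular collisions satisfy $y_*\geq\rho y/3$, since $y\leq y_*+2d_i$.

\subsection{Almost monotonicity: proof of Proposition~\ref{p.lyap}}

\begin{proof}
Write $\Psi=\Psi_j=\Phi(\mathcal E,\kappa^3\psi)$, where $\mathcal E$ is the appropriate multiple of $y^2$.

\smallskip
{\bf Step one: regular collisions.} Let $\Phi_1,\Phi_2\in[0,1]$ be the partial derivatives of $\Phi$ at $(\mathcal E(y),\kappa^3\psi(y))$. By concavity and homogeneity, $\Psi\leq\Phi_1\mathcal E+\Phi_2\kappa^3\psi$ everywhere, with equality at $y$. If $\Phi_1>0$, then $y\leq a^{1/3}$ and $\mathcal E(y)\leq2\kappa^3\psi(y)$. Since $y_*\les\rho y$, \eqref{e.psi} then gives $\Psi(y_*)=\mathcal E(y_*)$. By conservation of energy, we have in all cases
\be\label{e.concave}
	\Delta\Psi\leq\Phi_2\kappa^3\Sigma-(1-\Phi_1)\Psi(y_*),\qquad\text{where }\Sigma=\psi(y')+\psi(y_*')-\psi(y).
\ee
At levels $i\leq12$, we have $\Phi_1=0$ and $\Phi_2=1$. We now evaluate $\Sigma$ using~\eqref{e.regular}.

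For a kick of level $i$, $\psi(y)\geq\eps^{-\beta}g_i$. The outgoing speeds lie in $[\vartheta d_i/2,2d_i]$, and they hit a tooth with probability $\les_\vartheta\eps$ by Lemma~\ref{l.pair}.(ii). Thus $\Ex\,\psi(\hat y)\les_\vartheta g_i$, and $\Ex\,\Sigma\leq-\frac12\eps^{-\beta}g_i$. This gives the terms involving $K_i$.

For emissions and trap collisions of level $i\leq11$, we have $\Sigma=0$, with one exception: $\Sigma=3\kappa^{-1/2}g_{12}$ for emissions of level $11$. These contribute at most $C_L\kappa^{5/2}V_{11}$. For trap collisions of level $1$, the last term of~\eqref{e.concave} gives the term $\cD$.

Now let $i\geq12$. A trap collision has $\Sigma\leq-\kappa^{-1/2}g_i$. If $\cin(y/d_i)=0$, an emission has
\[
	\Sigma=g_i\big(-L^{-2}+O(\rho)+3\kappa^{-1/2}L^\nu\big)<0.
\]
If $\cin(y/d_i)>0$, an emission has $\Sigma\leq2g_i$. For such a pair $(y,y_*)$, however, $\lambda_i^\sE\leq q^{i+1}$ and $\lambda_i^\sT\geq\kappa q^i$. The combined contribution of the two types is therefore nonpositive.

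\smallskip
{\bf Step two: irregular collisions at extreme speeds.} It remains to show that irregular collisions contribute at most $C_Lk\kappa^{-2}+o(1)$ to $\dot\cW_j$. Since $\eps$ is small in terms of $\vartheta$, Lemma~\ref{l.pair} gives
\be\label{e.crude}
	\sum_{i,\bullet}\lambda_i^\bullet\,\Ex\,\psi(\hat y)\leq
	\begin{cases}
		C_\eps\,y^\gamma G(y)&\text{always},\\
		C_\kappa\,y^\gamma G(y_*)&\text{if }y_*\geq3\ell y.
	\end{cases}
\ee
If $y\leq R$, then $\Delta\Psi\leq\Delta\mathcal E=0$. If $R<y\leq y_0$, then $\mu([\rho y/3,y])\les_\rho y^\nu$ by~\eqref{e.mass} and the definition of $R$. These pairs thus contribute $\les_\rho y_0^{\nu+\gamma}=o(1)$.

From now on, $y>y_0$. Then $y_*\geq a^{1/3}$, and so $\Delta\Psi\leq\kappa^3\Delta\psi$. By~\eqref{e.mass} and~\eqref{e.crude}, the pairs with $y_*<3\ell y$ contribute
\[
	\les_\eps\int_{y\geq R}y^\gamma G(y)\,\mu([R,3\ell y])\dd\mu(y)\les_\eps\ell^\alpha=o(1).
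\]
For the other pairs, we use that
\be\label{e.product}
	y^\gamma G(y_*)\dd\mu(y)\dd\mu(y_*)\les\min\{y^{\nu+\gamma},y^{\gamma+2\alpha}\}\dd\hat\mu(y)\dd\hat\mu(y_*).
\ee
Let $M$ be a large number, chosen after $\kappa$ and before $w$. By~\eqref{e.crude} and~\eqref{e.product}, the pairs with $y\notin[M^{-1},M]$ contribute at most $C_\kappa M^{-c}$, which is as small as we wish.

\smallskip
{\bf Step three: the remaining irregular collisions.} Let $y\in[M^{-1},M]$ and $y_*\geq3\ell y$. By Lemma~\ref{l.pair}.(iii), \eqref{e.mass}, and the bound $y_*^{\nu/2-1}\leq G(y_*)$, emissions and trap collisions contribute $o(1)$. So does the effect of kicks on $\psi^{\rm t}$. Only the effect of kicks on $\psi^{\rm s}$ is left.

Let $\mathcal R=[a^{1/3},\infty)\cap\big((0,d_{11}/4]\cup\bigcup_i[1.1d_i,2d_i]\big)$. On this set, $\psi\gtrsim_L\kappa^{-1/2}G\langle y\rangle^{-\alpha}$. Hence $\hat\mu(\mathcal R)\les_L\kappa^{-5/2}$ by~\eqref{e.mass}. By Lemma~\ref{l.pair}.(i)--(ii) and~\eqref{e.product}, the pairs with $y,y_*\in\mathcal R$ contribute $\les_L\kappa^3k\hat\mu(\mathcal R)^2\les_Lk\kappa^{-2}$.

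In a kick with $y_*\leq y/100$, we have $y\in[1.1d_i,2d_i]$, because $|y-r|\leq y_*$. It follows that both speeds lie in $\mathcal R$ whenever $y_*\leq2d_{12}$. Thus the other pairs satisfy $2d_{12}<y_*\leq y\leq M$. On $[\frac32d_{12},\infty)$, the function $\psi^{\rm s}$ has Lipschitz constant $\les_L1$, since the terms containing $\cin$ vanish there. These kicks have total rate $\les_\kappa1$ and move each speed by at most $2M\vartheta$. They therefore contribute $o(1)$.

Integrating in time and using $C_L\Gamma k\kappa^{-2}\ll\kappa^{-1/2}$ finishes the proof.
\end{proof}

\subsection{The reduced system: proof of Proposition~\ref{p.ode}}

\begin{proof}
Collisions with $y<d_{12}/2$ change neither $Z$ nor any observable of level $i\leq12$, so we consider only $y\geq d_{12}/2$. The test functions are uniformly bounded. We may therefore discard any family of collisions whose total rate is $o(1)$ in $L^1(0,\tau)$.

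\smallskip
{\bf Step one: negligible collisions.} By Proposition~\ref{p.lyap} and~\eqref{e.boot},
\[
	\int_0^\tau K_i\dd t\les_\kappa\min\big\{\eps^\beta g_i^{-1},\ \eps^{-1}(q/4)^i\big\}.
\]
For $i<0$, we take the geometric mean with weights $1-\beta/4$ and $\beta/4$. Since $q^{\beta/4}\geq64$, the result is $\les_\kappa\eps^{\beta/2}2^i$. Hence regular kicks are negligible.

Next we use~\eqref{e.mass} and Lemma~\ref{l.pair}.(i). Regular emissions and trap collisions with $y_*>\rho d_{12}$ have total rate
\[
	\les_\kappa\sum_{i\leq12}q^i2^{-i}(\rho d_i)^\alpha=o(1).
\]
Irregular emissions and trap collisions have total rate
\[
	\les_\kappa\iint_{y\geq d_{12}/2,\ y_*\geq R}y^\gamma(wy/y_*)^\alpha\dd\mu\dd\mu\les_\kappa w^\alpha.
\]
Irregular kicks with $y_*<3\ell y$ have total rate $\les_\eps\ell^\alpha$. The other irregular kicks have total rate $\les_\kappa1$. Among them, those with $y>M$ or $d_i<M^{-1}$ have total rate $\les_\kappa M^{-c}$, where $M$ is as in the previous proof.

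Each remaining kick moves the speeds by at most $2M\vartheta\ll w$. These kicks therefore change $N_i$, $V_i$, and $[\zeta_b]_i$ at a rate $o(1)$. By Lemma~\ref{l.pair}.(ii) and $h\ll\vartheta^2$, the probability that an outgoing speed lies in the support of $\cout(\cdot/d_j)$ for some $j\leq12$ is $o(1)$. We discard these outcomes too.

\smallskip
{\bf Step two: the balance laws.} Only two kinds of events are left. The first are the collisions counted by $E_i$ and $D_i$, which act as in~\eqref{e.regular}. The second are kicks, whose only effect is to remove particles from the supports of the functions $\cout(\cdot/d_i)$.

For a particle of speed $z$ in such a support, let $\mathsf f_i(z)$ be the rate at which it undergoes an irregular kick or an emission counted by $E_i$. Set
\[
	F_i=\int\cout(z/d_i)\,\mathsf f_i(z)\dd\mu(z).
\]
An emission of level $i-1$ creates one particle in $\{\cin(\cdot/d_i)=1\}$. A trap collision of level $i$ removes one particle from $\{\cout(\cdot/d_i)=1\}$, and its products lie in no shell. An emission of level $i$ preserves $V_i$, lowers $[\zeta_b]_i$ by at most $b^{-1}+o(1)$, and leaves the emitter outside the support of $\cout(\cdot/d_i)$. Thus
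\[
	\dot V_i=E_{i-1}-D_i,\qquad \dot X_i+\dot Y_i=E_{i-1}-D_i-F_i,\qquad \frac d{dt}[\zeta_b]_i\geq E_{i-1}-D_i-\frac{E_i}b,
\]
which gives (ii). No event increases $Y_i$, and $W^\sT\geq\kappa$ near the support of $\cin$. This gives (iii). In the same way,
\be\label{e.VX}
	\dot V_i-\dot X_i\leq\int\cin(z/d_i)\,\mathsf f_i(z)\dd\mu(z).
\ee
A collision counted by $E_j$ or $D_j$ leaves $N_i$ unchanged if $j\geq i$. If $j<i$, it changes $N_i$ by $0$ or $-1$. This gives (i).

\smallskip
{\bf Step three: the escape rate.} Let $0\leq i\leq11$ and $|z/d_i-1|\leq6h$. Emissions contribute exactly $q^{i+1}m$ to $\mathsf f_i(z)$. If the partner has speed in $[0.9d_i,1.05d_i]$, the range of $r/d_i$ contains the support of $W^\sK$, so $\lambda_i^\sK\gtrsim kq^i$. Hence $\mathsf f_i(z)\geq q^i(qm+ckV_i)$.

For the upper bound, a kick of level $j\geq i$ requires a partner with speed in $[0.79d_i,2.9d_i]$. On this interval, either $\zeta(\cdot/d_i)=1$ or $\psi\geq1$, so its mass is at most $V_i+2\kappa^{-3}$. For such partners, $\sum_{j\geq i}\lambda_j^\sK\les kq^i$ by Lemma~\ref{l.pair}.(i). A kick of level $j<i$ requires a partner with speed in $[1.7d_j,1.9d_j]$, and this interval has mass at most $2\kappa^{-3}/g_j$. These kicks contribute
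\[
	\les_Lk\kappa^{-3}\sum_{j<i}\frac{q^j}{g_j}\big(1+\eps^{-1}\mathbf 1_{z<\ell d_j}\big)\les_Lk\kappa^{-3},
\]
since $\ell$ is small in terms of $\eps$. As $m\leq2$, we obtain $\mathsf f_i(z)\leq q^i(3q+CkV_i)$. Together with~\eqref{e.VX}, this gives (iv).

\smallskip
{\bf Step four: the center of the trap.} An emission of level $0$ with $y_*\leq\bar a/8$ has $|y_*'-d_1|\leq\bar a/4$, so it increases $Z$ by one. By~\eqref{e.Psi}, $\mu([0,\bar a/8])\geq m-C_L\eta$. This gives the first term in (v).

Emissions and kicks decrease $Z$ at a rate at most $F_1$. A trap collision with $|y-d_1|\leq\bar a/2$ and $y_*\leq\bar a/2$ has $\lambda_1^\sT=\kappa q$, so these decrease $Z$ at a rate at most $\kappa qmZ$. By~\eqref{e.Psi}, the trap collisions of level $1$ with $\bar a/2<y_*\leq\rho d_{12}$ have total rate at most $C_L\eta\cD$. This proves (v).
\end{proof}

\subsection{Regeneration of the tail: proof of Proposition~\ref{p.spread}}

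\begin{proof}
Let $I_0=[(1+\frac1{20L^2})y_1,(1+\frac1{10L^2})y_1]$, which is contained in $(y_2,y_0)$. Near $y_1$, the supports of the functions $W^\bullet(\cdot/d_i)$ are covered by intervals of length at most $L^{-4}y_1$ that are at least $y_1/(3L^2)$ apart. Hence $I_0$ contains an interval $I$ of length $L^{-3}y_1$ whose distance to all of these supports is at least $L^{-3}y_1$. Let $\varphi$ be a cutoff supported in $I$, equal to $1$ on the middle third of $I$, with derivative $\les_Ly_1^{-1}$. We bound $\frac d{dt}\int\varphi\dd\mu$ from below.

\smallskip
{\bf Step one: the gain.} Choose $j$ with $y_1/(2L)<d_j\leq y_1/2$, and let $y,y_*\in[y_1,y_2]$. Then $\lambda_j^\sE\gtrsim_Lwy_1^\gamma$. For such an emission,~\eqref{e.kinematics} gives
\[
	(y')^2=y^2-\frac{|\xi|^2}{r^2}(y^2-y_*^2)-2|\xi|\cos(\theta/2)\,|v_\perp|\cos\varpi.
\]
Here $\varpi$ is the uniformly distributed azimuth, and $v_\perp$ is the component of $v$ orthogonal to $v-v_*$. The parallel component has length $(r^2+y^2-y_*^2)/(2r)\leq y_1/3$, so $|v_\perp|\geq y_1/2$. Thus the first two terms sum to $y_1^2(1+O(L^{-3}))$, and the amplitude of the last lies in $[y_1^2/(3L^2),y_1^2]$. It follows that $y'$ has density $\gtrsim y_1^{-1}$ on $I_0$. These collisions contribute at least $c_Lwy_1^\gamma\mu([y_1,y_2])^2$.

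\smallskip
{\bf Step two: the loss.} Negative contributions come only from incoming particles with speed in $I$. By the choice of $I$, the partner of such a particle has speed $z\geq L^{-3}y_1$. By Lemma~\ref{l.pair}.(i) and~\eqref{e.mass}, the partners with $z\geq R$ cause a loss $\les_\eps1$. This is $o(1)wy_1^\gamma$, since $y_1\leq10a$ and $\gamma<0$.

For $z\leq R$, we use that $\int_{[0,R]}(1+z/y_1)^2\dd\mu\les_\eta1$, which follows from~\eqref{e.mass}. Emissions and trap collisions have rate $\les_Lwy_1^\gamma(1+z/y_1)$. They cause a loss $\les_\eta wy_1^\gamma\mu(I)$. Kicks with $z\leq y_1/(3\ell)$ have rate $\les_\kappa y_1^\gamma$ and change $\varphi$ by $\les_L\vartheta(1+z/y_1)$. Kicks with larger $z$ have rate $\les_\eps y_1^\gamma$, but the mass of such partners is $\les_\eta\ell^2$. Hence kicks cause a loss at most $(C_\kappa\vartheta+C_\eps\ell^2)y_1^\gamma=o(1)wy_1^\gamma$.

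\smallskip
{\bf Step three: averaging.} We have shown that
\[
	c_L\,\mu([y_1,y_2])^2\leq C_\eta\,\mu([y_2,y_0])+\frac1{wy_1^\gamma}\frac d{dt}\int\varphi\dd\mu+o(1).
\]
We multiply by $Z$ and integrate in time. The collisions with $y\geq d_{12}/2$ have total rate $\les_\eps1$, so $|\dot Z|\les_\eps1$. After an integration by parts, the term containing the time derivative is $\les_\eps y_1^{|\gamma|}=o(1)$. This finishes the proof.
\end{proof}

\section{Breakdown of classical solutions: Theorem~\ref{t.classical}}\label{s.classical}

The local theory of~\cite{HW} is stated for the kernel $B_0$, so we first check that it extends to $B_0+B_1$. Let $Q_0$ and $Q_1$ be the operators with kernels $B_0$ and $B_1$. We use the following results of~\cite{HW}, specialized to $x$-independent functions and numbered as in the arXiv version. Let $T\leq1$ and $0\leq g\in L^\infty([0,T];\cX)$.
\begin{enumerate}[(a)]
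	\item (Propositions 3.1 and 3.2.) For nonnegative data in $\cX$, the equation $\partial_tf=Q_0(g,f)$ has a nonnegative solution, and $\|f(t)\|_\cX\les e^{C\int_0^t\|g\|_\cX}\|f(0)\|_\cX$.
	\item (Lemma 2.5 and Proposition 2.8, as applied in Section 3.2.) For $f\in\cX$,
	\[
		\int\langle v\rangle^4H\,Q_0(g,H)\dd v\les\|g\|_\cX\|H\|_{L^{2,2}}^2\qquad\text{and}\qquad\|Q_0(H,f)\|_{L^{2,2}}\les\|H\|_{L^{2,2}}\|f\|_\cX.
	\]
	\item (Lemma 2.6.) $\cX$ embeds in $H^{j-1,6}$ when $n$ is large.
\end{enumerate}
In this section, constants may depend on $B$, $j$, and $n$.

\begin{lemma}\label{l.Q1}
We have $\|Q_1(g,f)\|_\cX\les\|g\|_\cX\|f\|_\cX$ and
\[
	\|Q_1(g,f)\|_{L^{2,2}}+\|Q_1(f,g)\|_{L^{2,2}}\les\|g\|_{L^{2,2}}\|f\|_{L^{\infty,6}}.
\]
\end{lemma}

\begin{proof}
On the support of $B_1$, we have $|v-v'|\approx|v-v_*'|\approx r$. For fixed $v$ and $\sigma$, the changes of variables $v_*\mapsto v'$ and $v_*\mapsto v_*'$ have Jacobians $(1\mp\cos\theta)/8\gtrsim1$. Hence
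\[
	\sup_v\iint B_1\big(|f(v')|+|f(v_*')|+|f(v_*)|\big)\dd\sigma\dd v_*\les\|f\|_{L^{\infty,4}}.
\]
Since $\langle v\rangle\les\max\{\langle v'\rangle,\langle v_*'\rangle\}$, this shows that $Q_1$ is a bounded bilinear map on $L^{\infty,n}$. Since $\langle v\rangle\leq\langle v'\rangle\langle v_*'\rangle$, it also gives the $L^{2,2}$ bound for the gain term, by the Cauchy--Schwarz inequality and the pre-post change of variables. For the loss term, we use that $|\cdot|^\gamma\in L^1+L^\infty$ and $L^{2,2}\subset L^1\cap L^2$.

Finally, $Q_1$ obeys the Leibniz rule. In each term of a derivative of order at most $j$, one factor carries at most $j/2$ derivatives. That factor lies in $L^{\infty,6}$ by (c) and the Sobolev embedding. The $H^{j,2}$ bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.classical}]
Let $g$ be as above. If $\lambda$ is a large multiple of $\sup_t\|g\|_\cX$, then $f\mapsto Q_1(g,f)+\lambda f$ preserves nonnegativity and has norm $\les\lambda$ on $\cX$. The solution in (a) is unique by (b), so we may sum the Duhamel series built on the propagator of $Q_0(g,\cdot)-\lambda$. This gives a nonnegative solution of $\partial_tf=Q(g,f)$ with
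\[
	\|f(t)\|_\cX\leq Ce^{Ct\sup\|g\|_\cX}\|f(0)\|_\cX.
\]
If $T$ is small in terms of $\|f(0)\|_\cX$, the map $g\mapsto f$ preserves the nonnegative part of a ball in $L^\infty([0,T];\cX)$. By (b) and Lemma~\ref{l.Q1}, it is a contraction there for the norm of $L^\infty([0,T];L^{2,2})$. This gives local existence, and the same estimate gives uniqueness.

The maximal solution is radial by uniqueness. It conserves mass and energy, and its entropy does not increase, so~\eqref{e.macro} holds. If $T_*>T_0$, it would be a radial weak solution that is bounded in $L^p$ on $[0,T_0]$. This contradicts Theorem~\ref{t.main}.
\end{proof}

\end{document}
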